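\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\delbar}{\bar\partial}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
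\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rnd}{\gamma^{\mathrm{rnd}}}
\newcommand{\aux}{\gamma^{\mathrm{aux}}}
\title{Uniform Bounds on Gromov--Witten Invariants\\ of Symplectic Manifolds in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the descendant Gromov--Witten invariants of any closed symplectic manifold, of genus $g$ and class $\beta$ with $n$ insertions of orders $k_1,\ldots,k_n$, are bounded by $C^{g+n+\omega(\beta)}(2g+n)!/k_1!\cdots k_n!$, where $C$ depends only on the manifold. This proves a conjecture of Zinger. It also shows that the potentials of all genera converge on a common domain, where they grow at most like $(2g)!$. We write each invariant as an integral over a randomly perturbed moduli space and estimate this integral relative to the moduli space of domain curves.
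\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main Result}
The generating functions of Gromov--Witten theory are formal power series, and they have been expected to converge since the beginning of the subject (see \cite[\S4.3]{KM94} and \cite[Conjecture 8.1.2]{CK99}). A precise form of this expectation is due to Zinger \cite[Conjecture 1]{Zin14}. Given a closed symplectic manifold $(X,\omega)$, a genus $g$ and a finite set of cohomology classes from which the $a_i$ are drawn, he conjectured that there is a constant $C_g$ with
\begin{align}\label{zinger}
|\langle\tau_{k_1}a_1,\ldots,\tau_{k_n}a_n\rangle_{g,\beta}|\le C_g^{\,n+\omega(\beta)}\frac{n!}{k_1!\cdots k_n!}
\end{align}
whenever $n+\omega(\beta)>0$. He proved this for projective spaces \cite{Zin18} and, in genus $0$ with ambient insertions, for complete intersections \cite{Zin14}. Convergence has been established for further targets using quantum Lefschetz, semisimplicity, homogeneity or torus actions \cite{Iri07,CI15,LLYZ26,Mil26,Iri26}. For an arbitrary smooth projective variety, McLean \cite{McL26} bounds the primary genus $0$ invariants by $n!\,(C\omega(\beta))!$, which does not give convergence. For symplectic targets, \cite{Swa21b} bounds the covering numbers of the genus $0$ moduli spaces, by a function which is far from exponential.

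In this article we prove \eqref{zinger} for every $X$ and every $g$, with the optimal dependence on $g$.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a closed symplectic manifold and fix a norm on $H^*(X;\bR)$. There is a constant $C$ such that
\begin{align}\label{main-bound}
|\langle\tau_{k_1}a_1,\ldots,\tau_{k_n}a_n\rangle_{g,\beta}|\le C^{\,g+n+\omega(\beta)}\,\frac{(2g+n)!}{k_1!\cdots k_n!}\,\prod_{i=1}^n\|a_i\|
\end{align}
for all $g,n,k_i\ge0$, $\beta\in H_2(X;\bZ)$ and $a_i\in H^*(X;\bR)$. The same bound holds for ancestor invariants.
\end{theorem}

Since $(2g+n)!\le2^{2g+n}(2g)!\,n!$, this implies \eqref{zinger}. It also gives the following statement, in which the growth in $g$ is the one predicted for closed string theories by Shenker \cite{She91}.

\begin{corollary}\label{conv}
There are $\delta,C>0$, independent of $g$, such that the potential
\begin{align}
\mathcal F_g=\sum_{n,\beta}\frac{q^\beta}{n!}\Big\langle\sum_k\tau_kt_k,\ldots,\sum_k\tau_kt_k\Big\rangle_{g,\beta}
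\end{align}
converges absolutely, with $|\mathcal F_g|\le C^{g+1}(2g)!$, whenever $\sum_k\|t_k\|/k!\le\delta$ and $|q^\beta|\le\delta^{\omega(\beta)}$ for all effective $\beta$.
\end{corollary}

Our starting point is the idea of \cite{Swa21a}. A moduli space of maps should be studied relative to the moduli space of domains, using constructions which are natural in families, and over a fixed domain a map should be located by its values at finitely many points. We make this quantitative. Put $N\approx g+n+\omega(\beta)$. After adding $O(N)$ marked points, a map on a fixed domain is determined up to a small error by its values at $O(N)$ points. So each fibre should contribute $C^N$, while the factorial comes from the volume of the moduli space of curves.

To turn this into a bound on a virtual count, we need a perturbation which is transverse, and has bounded derivative, uniformly in $N$. Patching local charts by a partition of unity does not provide one: a loss which grows with $N$, repeated in $O(N)$ directions, is worse than exponential. We instead let the perturbation depend on many additional points of the domain, each carrying a small bump. We integrate over these points against a canonical closed form whose restriction to each domain is a probability measure. Closedness means that the invariant is unchanged, and positivity lets us treat the points as independent random variables. The bumps have decreasing amplitudes, so a region which is first visited by a late point is poorly perturbed. We show that the expected cost of this is only $C^N$.

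\begin{remark}[Sharpness]
For a point we have $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$ and $\langle\tau_{k_1},\ldots,\tau_{k_n}\rangle_0=(n-3)!/\prod k_i!$ when $\sum k_i=n-3$. So the factorials in \eqref{main-bound} cannot be improved.
\end{remark}

\begin{remark}[Definition of the Invariants]
We use the invariants of Hofer--Wysocki--Zehnder \cite{HWZ17}; see \cite{Sch19} for their axioms. These allow insertions from $\Mbar_{g,n}$ and thus include the ancestors. Descendants are not constructed in \cite{HWZ17}. We obtain them from the ancestors by the universal relations of \cite{KM98}, recalled in \S\ref{desc}. We do not address the comparison with other constructions of the virtual class.
\end{remark}

\begin{remark}[Other Sources]
The metric of \S\ref{metrics} is the one-dimensional case of a twisted constant scalar curvature metric; see \cite{DR19} for the relation of these to stable maps. Thick-thin decompositions of holomorphic curves with linearly many pieces appear in \cite{Gro13}. Integrating over a family of perturbations against a Thom form follows \cite{MQ86} and \cite{FOOO20}, and \S\ref{estimates} is in the spirit of the Kac--Rice formula.
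\end{remark}

\subsection{Guide to the Article}
In \S\ref{metrics}, we put a canonical metric on the domain of a map and describe its geometry. In \S\ref{local}, we prove the local estimates which are uniform in $g,n,\beta$. In \S\ref{problem}, we define the perturbed moduli space, state the key estimate (Theorem \ref{key}) and express the invariants as integrals. In \S\ref{estimates}, we prove this estimate, and in \S\ref{finish} we deduce Theorem \ref{main}. Appendix \ref{appx} contains three lemmas which do not involve $X$.

\subsection{Conventions}
Fix a compatible almost complex structure $J$. Until \S\ref{desc} we assume $2g-2+n>0$ and $\omega(\beta)\ge0$, and we put
\begin{align}
N=g+n+\lceil\omega(\beta)\rceil,\qquad A=2\pi(2g-2+n)+\omega(\beta).
\end{align}
The letters $C,c$ denote positive constants which are independent of $g,n,\beta$, and $\asymp$ means equivalence up to such constants. Thus $A\asymp N$. Constants which may depend on $g,n,\beta$ are written $C_*$. The \textbf{comass} of an alternating form on a normed space is its supremum on tuples of unit vectors.

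\section{Adapted Metrics}\label{metrics}
\subsection{Existence and the Gradient Bound}
A \textbf{curve} $b=(\Sigma,p,u)$ is a prestable curve $\Sigma$ of genus $g$ with marked points $p=(p_1,\ldots,p_n)$, and a map $u:\Sigma\to X$ in class $\beta$ which is of class $C^{15}$ on each component. Let $\Sigma^\circ$ be the complement of the nodes and marked points. For a component $\Sigma^\circ_v$ of $\Sigma^\circ$, put $A_v=-2\pi\chi(\Sigma_v^\circ)+\int_{\Sigma_v^\circ}u^*\omega$.

\begin{definition}[Adapted Metric]
A conformal metric $h$ on $\Sigma^\circ$, with curvature $K$ and area form $dA$, is \textbf{adapted} if it is uniformly equivalent to a hyperbolic cusp near each puncture and
\begin{align}\label{adapted}
dA=u^*\omega-K\,dA.
\end{align}
\end{definition}

\begin{lemma}\label{exist}
An adapted metric exists if and only if every $A_v$ is positive. It is unique and has total area $A$.
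\end{lemma}
\begin{proof}
For any conformal metric put $F_h=(u^*\omega-K\,dA)/dA$. Then
\begin{align}\label{conformal}
F_{e^{2\varphi}h}=e^{-2\varphi}(F_h+\Delta_h\varphi).
\end{align}
Work on one component and let $h_1$ be a hyperbolic cusp near each puncture. Then $F_{h_1}$ tends to $1$ at the punctures and has integral $A_v$. If $A_v>0$, choose $F'>0$ with the same integral and equal to $F_{h_1}$ near the punctures. Solve $\Delta\varphi=F'-F_{h_1}$ on the closed surface. Since $\varphi$ is bounded and harmonic near the punctures, we may cut it off slowly, deep in the cusps. We obtain a compactly supported $\varphi$ such that $h_2=e^{2\varphi}h_1$ has $0<\inf F_{h_2}\le\sup F_{h_2}<\infty$. Constants are now sub- and supersolutions of $\Delta_{h_2}\psi=e^{2\psi}-F_{h_2}$. This gives an adapted metric $e^{2\psi}h_2$ with
\begin{align}\label{barrier}
\inf F_{h_2}\le e^{2\psi}\le\sup F_{h_2}.
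\end{align}
Conversely, if $e^{2\psi}h_1$ is adapted, then $\psi$ and $\Delta\psi$ are bounded. Hence $\int\Delta\psi=0$ and the area is $A_v$. If $h$ and $e^{2\psi}h$ are both adapted, then $\Delta\psi=e^{2\psi}-1$, and $\psi=0$ by the Omori--Yau maximum principle.
\end{proof}

Norms and distances on $\Sigma^\circ$ will refer to the adapted metric unless we say otherwise. Note that $|u^*\omega/dA|\le\frac12|du|^2$.

\begin{lemma}[Gradient Bound]\label{gradient}
After multiplying $\omega$ by a sufficiently large constant, there is $\varepsilon_1>0$ such that $\sup(|\delbar_Ju|+|\nabla\delbar_Ju|)\le\varepsilon_1$ implies $\sup|du|\le2$.
\end{lemma}
\begin{proof}
Otherwise, take counterexamples $u_i$ for which the multiple of $\omega$ tends to infinity and $\varepsilon_1$ tends to $0$. Put $\lambda_i=\sup\frac12|du_i|^2>2$. For the metric $\lambda_ih_i$, the energy density has supremum $1$ and the curvature is bounded by $2$. Pull back by the exponential map at points where the energy density tends to $1$, and use isothermal coordinates. By elliptic estimates, a subsequence of the metrics and maps converges in $C^1$ on a disc. The limit map is holomorphic with values in a Hermitian vector space. Its energy density $f$ has maximum $f(0)=1$, and the limit metric has curvature $K=f-\lim\lambda_i^{-1}$; in particular it is smooth. As $\log|u'|^2$ is subharmonic, we get $\frac12\Delta\log f\ge K\ge\frac12$ at $0$. This is impossible at a maximum.
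\end{proof}

Rescaling $\omega$ only changes the constant in Theorem \ref{main}. We fix a scale at which Lemma \ref{gradient} holds and every nonconstant $J$-holomorphic sphere has area greater than $4\pi$. Every stable $J$-holomorphic curve then has an adapted metric.

\subsection{Approximately Holomorphic Curves}
Embed $X$ in a Euclidean space and fix vector fields $Y=(Y_1,\ldots,Y_m)$ spanning $T_X$. A \textbf{scalar form} is a $\bC^m$-valued $(0,1)$-form $\gamma$. It determines a $u^*T_X$-valued form $\gamma\cdot Y(u)$.

Suppose $|du|\le3$, so that $|K|\le6$. We use two standard consequences of the curvature bound. First, the function
\begin{align}
w=\min(\text{injectivity radius},\tfrac1{10})
\end{align}
is $1$-Lipschitz, and where $w<\frac1{10}$ it is half the length of the shortest geodesic loop. Second, for a small universal $c_0$, every $x\in\Sigma^\circ$ has a \textbf{chart}, by which we mean a holomorphic map $\phi:\{|z|\le2\}\to\Sigma^\circ$ with $\phi(0)=x$ and $c_0<|\phi'|<2c_0$. Charts need not be injective. Write $\|\cdot\|_{j,x}$ for the supremum, over charts at $x$, of the H\"older norm of order $j$ on the unit disc. Put $\|\cdot\|_j=\sup_x\|\cdot\|_{j,x}$ and fix $l=10\frac12$.

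\begin{definition}[The Space $\cK$]
Given a small $r>0$, let $\cK$ be the set of isomorphism classes of curves which have an adapted metric and satisfy $|du|\le3$ and $\delbar_Ju=\gamma\cdot Y(u)$, for some scalar form $\gamma$ supported in $\{w\ge r\}$ with $\|\gamma\|_{l+5}\le\varepsilon_0r^2$. Let $\cK^\circ\subset\cK$ consist of the smooth maps whose domain has no nodes.
\end{definition}

We fix $\varepsilon_0$ so small that Lemma \ref{gradient} gives $|du|\le2$ on $\cK$. The moduli space $\Mbar=\Mbar_{g,n}(X,J)_\beta$ of stable maps lies in $\cK$. The number $r$ will be chosen in Proposition \ref{right-inverse}, and until then all constants are independent of it.

For $b\in\cK$, bootstrapping bounds $\|du\|_{l+5}$, and then \eqref{adapted} bounds the metric in $C^{l+5}$ in every chart. The derivative of $u$ along a geodesic loop has mean zero. Therefore, if $w(x)<\frac1{10}$,
\begin{align}\label{loop}
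|du(x)|\le C\Big(w(x)\sup_{B(x,w(x))}|\nabla du|+|\delbar_Ju(x)|\Big).
\end{align}
In particular $|du|\le Cw$ everywhere, and $w\ge c$ on $T=\{|du|\ge1\}$. Fix a constant $R$ much smaller than this $c$.

\begin{definition}[Nets]
A \textbf{net} for $b$ is an ordered finite set $S\subset\Sigma^\circ$ whose points are at least $R/4$ apart, such that each of $S$ and $T$ lies in the open $R$-neighborhood of the other.
\end{definition}

\begin{lemma}\label{nets}
Let $b\in\cK$.
\begin{enumerate}[\normalfont(a)]
\item Every net has at most $CN$ points. For some $V$, the nets with $V$ points have measure at least $c^VV!$ in $(\Sigma^\circ)^V$.
\item For every net $S$, the surface $\Sigma^\circ\setminus S$ has a complete hyperbolic metric $h_S$. Let $\bar h_S$ be obtained from $h_S$ by capping off the cusps at $S$ conformally, in a fixed standard way. Then $h\asymp\bar h_S$, and their injectivity radii, truncated at $\frac1{10}$, are equivalent.
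\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim follows by comparing areas. For the second, take a maximal $R/2$-separated subset of $T$, move each point by less than $R/8$, and order the result arbitrarily.

(b) Put $\psi_0(t)=\frac14(t/R-1-\log(t/R))$ for $t\le R$, and $\psi_0=0$ for $t\ge R$. Let $\psi=\sum_{y\in S}\psi_0(d(\cdot,y))\ge0$. At distance $t<R$ from $S$, the curvature bound gives $\Delta\psi\ge1/(8Rt)$, while $e^{2\psi}\le C(R/t)^{1/2}$. Elsewhere $\psi=0$ and $K\le-\frac12$. So $e^{2\psi}h$ has curvature at most $-c$ on $\Sigma^\circ\setminus S$. By the Ahlfors--Schwarz lemma, this surface is hyperbolic and $h\le Ch_S$. The Schwarz lemma, applied to charts, gives $h_S\le C_th$ at distance at least $t$ from $S$.

It also shows that, for a fixed small $t$, the ball $B(y,2t)$ about $y\in S$ lies in the standard neighborhood of the cusp at $y$. The canonical coordinate $z$ of this cusp is univalent on the ball. Koebe's distortion theorem and the equivalence $h\asymp h_S$ on $\partial B(y,t)$ then give $h\asymp|dz|^2$ on $B(y,t)$. Thus $h\asymp\bar h_S$. Both metrics have bounded curvature, so their ratio has bounded gradient. A geodesic loop of one therefore has bounded geodesic curvature for the other, and so cannot be much shorter than the truncated injectivity radius of the other.
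\end{proof}

By the collar lemma, $w\ge c$ outside a union of disjoint \textbf{thin cylinders}, namely the collars and the uncapped cusps of $h_S$. On each of them $h_S=\varrho^2|dz|^2$, where $z\in\bC/2\pi i\bZ$, the function $\varrho$ depends only on $\operatorname{Re}z$, and
\begin{align}\label{cylinder}
\varrho\le\tfrac1{10},\qquad|(\log\varrho)'|\le\varrho,\qquad\textstyle\int\varrho^2\le C,\qquad w\asymp\varrho.
\end{align}
In particular, $w$ varies by a bounded factor on each chart.

\begin{lemma}[Decay]\label{decay}
On $\cK$ we have $\|du\|_{l+4,x}\le Cw(x)^2$. The part $\{\varrho\le t\}$ of a thin cylinder has image of diameter at most $Ct$.
\end{lemma}
\begin{proof}
We have $\|\gamma\|_{l+5,x}\le Cw(x)^2$ by the definition of $\cK$. From $|du|\le Cw$, Schauder estimates give $|\nabla du|\le Cw$. Now \eqref{loop} gives $|du|\le Cw^2$, and we apply Schauder estimates again. The second claim follows by integration, using \eqref{cylinder}.
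\end{proof}

\subsection{Compactness}
Curves in $\cK$ are stable, because $A_v>0$ forces an unstable component of the domain to have positive symplectic area. We give $\cK$ the Gromov topology. Thus $b_i\to b$ if, after adding marked points, the domains converge as stable curves and the maps converge in the $C^0$ topology of \cite[\S3.2]{Swa21a}. As usual, stability makes limits unique. The convergence is \textbf{tame} if, in addition, the maps converge in $C^{l+3}_{\rm loc}$ away from the nodes of $b$ and are $J$-holomorphic on a fixed neighborhood of the nodes and marked points.

\begin{lemma}\label{compact}
\begin{enumerate}[\normalfont(a)]
\item $\cK$ is compact, and convergence in $\cK$ is tame.
\item Suppose that curves $b_i$, not assumed to lie in $\cK$, converge tamely to $b\in\cK$. For large $i$ they have adapted metrics, which converge to that of $b$ in $C^{l}_{\rm loc}(\Sigma^\circ)$. Moreover, $w_i$ and $|du_i|$ are uniformly small near the nodes and marked points of $b$.
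\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given a sequence, choose nets $S_i$ and pass to a subsequence along which $(\Sigma_i,p,S_i)$ converges as a stable curve. The metrics $h_{S_i}$ converge smoothly away from the special points. By Lemmas \ref{nets} and \ref{decay}, a further subsequence of $(h_i,u_i,\gamma_i)$ converges on compact subsets of $\Sigma^\circ$, and the maps converge in $C^0$. Near the nodes and marked points we have $w_i<r$, so the maps are holomorphic there. The limit metric is adapted, and the conditions defining $\cK$ pass to the limit.

(b) Let $h_{1,i}$ be the hyperbolic metrics of the stabilized domains, capped off at the added points. Apply the first step of Lemma \ref{exist} to their limit, obtaining a compactly supported $\varphi$. Near the nodes and marked points, $|du_i|_{h_{1,i}}$ is uniformly small by Gromov's Schwarz lemma. So the functions $F_{e^{2\varphi}h_{1,i}}$ are bounded above and away from zero, uniformly in large $i$. By \eqref{barrier}, the adapted metrics exist and are uniformly equivalent to $h_{1,i}$. The claims now follow from elliptic estimates and the uniqueness in Lemma \ref{exist}.
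\end{proof}

\section{Uniform Local Analysis}\label{local}
\subsection{Right Inverses}
Fix a $J$-linear connection on $T_X$. For $b\in\cK^\circ$, let $\cV$ and $\cW$ be the spaces of sections and of $(0,1)$-forms on $\Sigma^\circ$, with values in $u^*T_X$, for which the norms
\begin{align}
\|\xi\|_\cV=\sup|\xi|+\sup_xw(x)^{-1}\|\nabla\xi\|_{l-1,x},\qquad\|\alpha\|_\cW=\sup_xw(x)^{-1}\|\alpha\|_{l-1,x}
\end{align}
are finite. They contain the smooth sections on $\Sigma$. Let $D_u:\cV\to\cW$ be the linearization of $\delbar_J$.

\begin{definition}[Sufficient Maps]
Fix $\delta_0>0$. Let $F$ be a finite dimensional normed space and $\lambda$ a linear map from $F$ to smooth scalar forms supported in $\{w\ge r\}$. We call $\lambda$ \textbf{sufficient} if there is a linear map $\gamma\mapsto f(\gamma)\in F$, defined on scalar forms of class $C^l$ supported in $\{w\ge8r\}$, such that
\begin{align}
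\|f(\gamma)\|\le\|\gamma\|_l,\qquad\|\gamma-\lambda f(\gamma)\|_{l-1}\le\delta_0\|\gamma\|_l.
\end{align}
\end{definition}

\begin{proposition}\label{right-inverse}
There are constants $r,\delta_0,B$, independent of $g,n,\beta$, with the following property. If $b\in\cK^\circ$ and $\lambda$ is sufficient, then
\begin{align}
D_\lambda:\cV\oplus F\to\cW,\qquad D_\lambda(\xi,f)=D_u\xi-\lambda(f)\cdot Y(u)
\end{align}
has a right inverse $Q_\lambda$ of norm at most $B$. Its kernel has dimension $\operatorname{ind}D_u+\dim F\le CN+\dim F$.
\end{proposition}
\begin{proof}
Cover $\Sigma^\circ$, with bounded overlap, by thin cylinders and embedded discs of a fixed radius. By Lemma \ref{decay}, we can arrange that each piece maps into a small ball in $X$. In a complex frame on this ball, $D_u=\delbar+\mathsf a$, where $\mathsf a$ has order zero and $\|\mathsf a\|_{l,x}\le Cw(x)^2$.

On a disc, the Cauchy transform is a bounded right inverse of $\delbar$. On a thin cylinder, use convolution with $\frac1{2\pi}\coth(z/2)$. A form of norm $1$ is $a\,d\bar z$ with $|a|\le C\varrho^2$. The kernel is the sum of $\frac1{2\pi}\operatorname{sign}(\operatorname{Re}z)$ and a function which is integrable against $e^{|\operatorname{Re}z|/2}$. By \eqref{cylinder}, the first summand contributes a bounded function whose flat derivative is $O(\varrho^2)$, and the second contributes $O(\varrho^2)$. A chart has flat length $O(1/\varrho)$, so the convolution oscillates by $O(\varrho)$ on it. Schauder estimates in the chart now bound its $\cV$-norm.

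Take a partition of unity $\chi_j$ subordinate to the cover, and cutoffs $\tilde\chi_j$ equal to $1$ on the support of $\chi_j$, all with derivatives bounded and supported in $\{w\ge c\}$. Put $Q\alpha=\sum\tilde\chi_j\delbar^{-1}(\chi_j\alpha)$. Then $\|Q\|\le C$, and
\begin{align}
\mathsf R\alpha:=\alpha-D_uQ\alpha=-\sum(\delbar\tilde\chi_j+\tilde\chi_j\mathsf a)\,\delbar^{-1}(\chi_j\alpha)
\end{align}
satisfies $\|\mathsf R\alpha\|_{l,x}\le Cw(x)^2\|\alpha\|_\cW$. Thus $\mathsf R$ gains one derivative and one power of $w$.

Let $\chi$ be a cutoff with bounded derivatives, supported in $\{w\ge8r\}$ and equal to $1$ on $\{w\ge Cr\}$; on the thin cylinders take a function of $\log\varrho$. Write $\chi\mathsf R\alpha=\gamma\cdot Y(u)$, with $\gamma$ linear in $\alpha$ and $\|\gamma\|_l\le C\|\alpha\|_\cW$. Then
\begin{align}
\|\alpha-D_\lambda(Q\alpha,-f(\gamma))\|_\cW\le C(r+\delta_0/r)\|\alpha\|_\cW.
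\end{align}
Choose $r$ and then $\delta_0$ to make the factor at most $\frac12$, and sum a Neumann series. Bounded solutions of $D_u\xi=\alpha$ with $\alpha$ smooth on $\Sigma$ extend smoothly over the marked points, so the kernel has the stated dimension. Finally, $|c_1(\beta)|\le C\int|du|^2\le CN$.
\end{proof}

We fix $r,\delta_0,B$ from now on, with $r$ so small that $\{w>8r\}$ meets every component of every curve in $\cK$.

\subsection{Universal Forms}
In this subsection all maps are smooth and all domains are free of nodes. A \textbf{universal form} assigns a differential form to the base of every smooth family of curves, compatibly with pullback. Universal forms on the total space of the punctured domains are defined in the same way.

Locally, we trivialize a family so that the marked points are constant and the complex structure is constant near them. A tangent vector to the base is then represented by a pair $(\mu,\xi)$, where $\mu$ is a Beltrami differential vanishing near $p$ and $\xi$ is a section of $u^*T_X$. At $b\in\cK^\circ$ we put $\|(\mu,\xi)\|=\max(\|\mu\|_l,\|\xi\|_\cV)$.

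\begin{definition}[Wedge Norm]
For an alternating form $\alpha$ on a normed space, let $\|\alpha\|_\wedge$ be the infimum of $\sum|c_j|$ over all expansions $\alpha=\sum c_j\alpha_j$ in which each $\alpha_j$ is a product of $1$-forms and $2$-forms of comass at most $1$. This is submultiplicative. For a universal form, we take the supremum over $b\in\cK^\circ$.
\end{definition}

We now construct a unitary connection on the vertical tangent bundle of a family. Let $\dot h$ be the variation of the adapted metric, and $\dot h_0$ its trace-free part. Define a vector field $v$ on $\Sigma^\circ$ as the unique bounded solution of
\begin{align}\label{gauge}
(\nabla^*\nabla+1)v^\flat=-\operatorname{div}\dot h_0+\omega(\xi,du\circ j).
\end{align}
A change of trivialization adds $(\mathcal L_{v'}h,du(v'))$ to $(\dot h,\xi)$, for a bounded vector field $v'$. This adds $(\nabla^*\nabla-K+u^*\omega/dA)v'^\flat$ to the right side, and this equals $(\nabla^*\nabla+1)v'^\flat$ by \eqref{adapted}. So subtracting $v$ from the coordinate lift gives a horizontal lift $H$ which is independent of the trivialization. As in \cite{Bis86}, we extend the fibrewise Levi-Civita connection by $\nabla_H=\mathcal L_H+\frac12h^{-1}\mathcal L_Hh$. Let $\mathsf K$ be its curvature form, normalized to restrict to $K\,dA$ on the fibres. By \eqref{adapted},
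\begin{align}
\Omega=\ev^*\omega-\mathsf K
\end{align}
is a closed universal $2$-form which restricts to $dA$ on each fibre.

\begin{lemma}\label{variation}
Let $b\in\cK^\circ$. For $\|(\mu,\xi)\|\le c$, consider the curve with complex structure $\mu$ and map $\exp_u\xi$. In the charts of $b$, its adapted metric, the connection form and $\Omega$ are bounded by $C$, together with their first three derivatives in $(\mu,\xi,z)$.
\end{lemma}
\begin{proof}
Let $h_\mu$ be the metric in the conformal class $\mu$ with the area form of $h$. By \eqref{conformal}, the adapted metric $e^{2\varphi}h_\mu$ solves $\Delta_{h_\mu}\varphi-e^{2\varphi}+F_{h_\mu}=0$. The left side is a smooth function of $(\mu,\xi)$ and $\varphi\in C^l$, with values in $C^{l-2}$ and with uniformly bounded derivatives. Its derivative in $\varphi$ at the origin is $\Delta-2$. By the maximum principle and Schauder estimates, $\Delta-2$ and $\nabla^*\nabla+1$ have inverses $C^{l-2}\to C^l$ of norm at most $C$. The implicit function theorem bounds $\varphi$ and its derivatives, and then \eqref{gauge} bounds $v$ and its derivatives.
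\end{proof}

\subsection{Bumps}
Let $|du|\le3$ and $w(x)\ge2r$. Uniformize $\Sigma^\circ$ by a round disc centred at a lift of $x$. Scale the coordinate $\zeta$ of this disc so that $|d\zeta(x)|=1$; it is then unique up to rotation. By Koebe's theorem, there is a constant $\rho\le r/100$ such that $\zeta$ is univalent on $B(x,20\rho)$, with $\frac12\le|d\zeta|\le2$ there.

Fix a degree $d_0$. Let $\cL_x$ be the space of forms $P(\zeta,\bar\zeta)\,d\bar\zeta$, where $P$ is a $\bC^m$-valued polynomial of degree at most $d_0$, normed by the largest coefficient. Rotations act on the monomials by characters. So $\cL$ is a sum of tensor powers of the vertical tangent bundle, and as such is defined for all $x$. We call its elements \textbf{labels}. Fix a cutoff $\chi$ equal to $1$ on $[0,8]$ and supported in $[0,9]$. The \textbf{bump} with label $v\in\cL_x$ is the scalar form
\begin{align}
\fb(x,v)=\chi(|\zeta|/\rho)\,v,
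\end{align}
supported in $B(x,20\rho)\subset\{w>r\}$.

\begin{lemma}\label{bumps}
We can choose $d_0$ so that the following hold.
\begin{enumerate}[\normalfont(a)]
\item For $|v|\le1$ we have $\|\fb(x,v)\|_{l+5}\le C$. On the ball of Lemma \ref{variation}, the derivative of $\fb$ in $(\mu,\xi,x,v)$ is bounded by $C$ in the norm $\|\cdot\|_{l-1}$.
\item Let $\{z_\nu\}$ be a maximal $\rho$-separated subset of $\{w\ge8r\}$, and let $x_\nu\in B(z_\nu,\rho/2)$. Then $(v_\nu)\mapsto\sum\fb(x_\nu,v_\nu)$ is sufficient for the norm $c\max|v_\nu|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first bound is a Cauchy estimate. Moving $x$ changes $\zeta$ by an automorphism of a disc of radius at least $c$, and a rescaling. To vary $\mu$, lift it to the disc and extend it to the plane by reflection. Up to scale, the new $\zeta$ is the solution of the Beltrami equation fixing $0,1,\infty$. Its variation on $\{|\zeta|\le1\}$ is at most $C\sup|\dot\mu|$ by \cite{AB60}, and elliptic estimates bound the derivatives of this variation. The scale is controlled by Lemma \ref{variation}.

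(b) Use a partition of unity to write $\gamma=\sum\gamma_\nu$, with $\gamma_\nu$ supported in $B(z_\nu,2\rho)$. The cutoff in $\fb(x_\nu,\cdot)$ equals $1$ there. The inclusion $C^l\subset C^{l-1}$ on $\{|\zeta|\le9\rho\}$ is a norm limit of linear operators with values in polynomials of bounded degree. Apply one such operator to each $\gamma_\nu$. The supports have bounded overlap, so the required $d_0$ is independent of $b$.
\end{proof}

For each line summand of $\cL$, the connection gives an angular form $\theta$ and a Thom form $d(\chi_0(|v|)\theta)$, with $\chi_0$ a suitable monotone function. Let $\tau$ be the product of these forms. It is closed, has bounded coefficients, and restricts on each fibre to a probability measure with compact support in $\{|v|<1\}$. Thus $A^{-1}\Omega\wedge\tau$ is a closed universal form on the space of pairs $(x,v)$, and over each curve it is a probability measure.

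\section{Perturbed Moduli Problem}\label{problem}
\subsection{The Random Perturbation}
Fix a large integer $M$. Consider $MN$ pairs $(x_i,v_i)$ with $x_i\in\Sigma^\circ$, $v_i\in\cL_{x_i}$ and $|v_i|<1$. The points may coincide. Divide the indices into $M$ \textbf{layers} of size $N$, and let $s(i)\in\{1,\ldots,M\}$ be the layer of $i$.

We switch off the points which are too thin or too crowded. Let $\chi_1$ be a cutoff which vanishes on $[0,4]$ and equals $1$ on $[8,\infty)$. Put $\kappa_i'=\prod\chi_1(\text{length}/r)$, the product being over geodesic loops at $x_i$. Where $w\ge2r$, only boundedly many factors differ from $1$. So $\kappa_i'$ is smooth with bounded derivative, vanishes if $w(x_i)\le2r$, and equals $1$ if $w(x_i)\ge4r$.

Next, let $G$ be a mollification at scale $\frac1{10}$ of the function $\max(0,\min(1,\min_jt_j-2))$ on $\bR^{N-1}$. It is $1$-Lipschitz for the maximum norm, and independent of $t_j$ where $t_j\ge4$. Let $\kappa_i''$ be its value at $t_j=d(x_i,x_j)/\rho$, where $j$ runs over the other indices in the layer of $i$. For a small constant $\varepsilon$, define
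\begin{align}
\rnd=\varepsilon\sum_is(i)^{-4}\kappa_i'\kappa_i''\,\fb(x_i,v_i).
\end{align}
The points of one layer with nonzero coefficient are $\rho$-separated, so their bumps have bounded overlap. Write $y_i=(x_i,v_i)$. Lemmas \ref{variation} and \ref{bumps} give, with constants independent of $M$,
\begin{align}\label{rnd-bound}
\|\rnd\|_{l+5}\le C\varepsilon,\qquad\|\dot\gamma^{\rm rnd}\|_{l-1}\le C\varepsilon\Big(\|(\mu,\xi)\|+\sum_ss^{-4}\max_{s(i)=s}|\dot y_i|\Big).
\end{align}

\subsection{The Auxiliary Perturbation}
The points $x_i$ may all miss part of the curve. To retain transversality we add a multivalued perturbation of the usual kind, for which we need no uniform estimates.

\begin{lemma}\label{aux}
There are a finite dimensional normed space $E$ and, for each $b\in\cK$, a finite list of \textbf{branches} $\aux$, of total weight $1$, with the following properties. Each branch is a linear map from $E$ to scalar forms supported in $\{w>r\}$.
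\begin{enumerate}[\normalfont(a)]
\item Each branch is sufficient, and $\|\aux(e)\|_{l+5}\le C_*\|e\|$.
\item Let $b\in\cK^\circ$. On the ball $\|(\mu,\xi)\|\le1/C_*$, the branches extend to single-valued smooth functions whose derivatives are bounded by $C_*$ in $\|\cdot\|_{l-1}$. These extensions give the weighted branches at every point of $\cK$ in the ball.
\item Let $\eta>0$ be small and $\|e\|\le1$. The solutions in $\cK$ of $\delbar_Ju=\eta\aux(e)\cdot Y(u)$ form the weighted solution set $\Mbar_e$ of a small $\mathrm{sc}^+$-multisection in the sense of \cite{HWZ17}. For almost every $e$ this multisection is transverse, and the nodal curves have measure zero in $\Mbar_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Construction.} Let $b\in\cK$. Choose an $\operatorname{Aut}(b)$-invariant set of points $q_j$ which stabilize the domain and at which $u$ is immersed. Choose codimension $2$ slices $X_j$ transverse to $u$ at these points. Let $\cC\to\cS$ be the universal deformation of $(\Sigma,p,q)$. An \textbf{anchor} of a nearby curve $b'$ is an identification of its domain with a fibre of $\cC$, under which $u'$ is close to $u$ and sends each $q_j$ into $X_j$. As in \cite[\S6.3]{Swa21a}, the implicit function theorem shows that each $b'$ in a small neighborhood $O_b\subset\cK$ has $|\operatorname{Aut}(b)|$ anchors.

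Trivialize $\cC$ smoothly near the compact set $\{w\ge4r\}\subset\Sigma^\circ$. For $\bC^m$-valued $1$-forms supported in $\{w\ge6r\}$, approximate the inclusion $C^l\subset C^{l-1}$ by a finite rank operator with values in smooth forms supported in $\{w>4r\}$. Let $E_b$ be its range. By Lemma \ref{compact}, we may shrink $O_b$ so that, for each anchor, the map $e\mapsto e^{0,1}$ on $E_b$ is supported in $\{w'>r\}$ and is sufficient for a suitable norm.

The point of $\cS$, together with the values of $u'$ along smooth sections of $\cC$ avoiding the special points, distinguishes $b$ from every other anchored curve. By compactness, finitely many of these values distinguish $b$ from the whole boundary of a small neighborhood. So there is a function $\kappa_b:\cK\to[0,1]$, compactly supported in $O_b$ and equal to $1$ near $b$, which is given near its support by a smooth function of the point of $\cS$ and finitely many values of $u'$. We make it independent of the anchor by multiplying over all anchors.

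Choose finitely many $b$ so that the interiors of the sets $\{\kappa_b=1\}$ cover $\cK$. Put $E=\bigoplus E_b$ and $\aux(e)=\sum\kappa_be_b^{0,1}$, with one equally weighted branch for each choice of anchors. Then (a) holds.

\emph{Proof of} (b). By compactness the slices are uniformly transverse, so the points $q_j$ move with speed at most $C_*\|(\mu,\xi)\|$. The same then holds, in the Teichm\"uller norm, for the pointed curves $(\Sigma',p,q)$ and $(\Sigma',p,q,z)$. Here $z$ is any point which the anchor sends to a given compact set disjoint from the special points. The Teichm\"uller norm dominates any smooth metric on the Deligne--Mumford space (see \S\ref{teich}). So the point of $\cS$, and the image of $z$ in $\cC$, move with bounded speed. In holomorphic coordinates on $\cC$, the velocity of the anchor $\phi$ solves $\delbar\dot\phi=\mu\,\partial\phi$. This extends the bound across the points $q_j$, and also bounds the derivatives of $\dot\phi$. Integrating, the anchors and the formulas for $\kappa_b$ extend over a ball of radius $1/C_*$, with bounded derivatives. Continuation of anchors is reversible, which gives the last claim.

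\emph{Proof of} (c). If $b\notin\Mbar$, we choose $O_b$ with closure disjoint from $\Mbar$. If $b\in\Mbar$, we choose $O_b$ inside a polyfold chart centred at $b$ and inside a neighborhood controlling compactness. This is possible because tame convergence implies polyfold convergence, by exponential decay on necks \cite[Proposition B.11.1]{Par16}. In the chart, $\kappa_be_b^{0,1}\cdot Y(u)$ is an $\mathrm{sc}^+$-section, since it has order zero and vanishes near the nodes (compare \cite[\S4.3]{Swa21a}). Multiply it by an sc-smooth cutoff which equals $1$ near the support of $\kappa_b$ and whose support meets $\cK$ only in $O_b$. Symmetrizing and summing over $b\in\Mbar$ gives the multisection.

As $\eta\to0$, its solutions accumulate tamely on $\Mbar$, so they lie in $\cK$ by Lemma \ref{compact}(b). The solutions in $\cK$ accumulate on $\Mbar$ by Lemma \ref{compact}(a). So the two solution sets agree for small $\eta$. Finally, for $b\in\Mbar$, unique continuation allows us to enlarge $E_b$ until it covers the cokernel of $D_u$. This condition is open, also across nodal degenerations \cite[\S4.3]{Swa21a}, so we may assume that it holds on $O_b\cap\Mbar$. Sard's theorem, applied on each stratum, completes the proof.
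\end{proof}

\subsection{The Moduli Space and the Integral Formula}
Take $\varepsilon$ and $\eta$ so small that $\rnd$ and $\eta\aux(e)$ have norm $\|\cdot\|_{l+5}$ at most $\varepsilon_0r^2/3$. They will be decreased once more in Lemma \ref{coords}, independently of $M$.

\begin{definition}[The Space $Z$]
Let $Z$ consist of the tuples $(t,b,(y_i),e)$ with $t\in[0,1]$, $b\in\cK^\circ$ and $\|e\|<1$, which satisfy
\begin{align}\label{pde}
\delbar_Ju=\big(t\rnd+\eta\aux(e)\big)\cdot Y(u).
\end{align}
Let $Z_t$ be the fibre over $t$. Fix a probability volume form $\varpi$ with compact support in the open unit ball of $E$, and put
\begin{align}
\Theta=\varpi\wedge\bigwedge_i\Theta_i,\qquad\Theta_i=y_i^*(A^{-1}\Omega\wedge\tau).
\end{align}
\end{definition}

Every solution of \eqref{pde} near a point of $Z$ again lies in $\cK^\circ$, since $|du|\le2$ on $\cK$. Integrals over $Z$ are weighted sums of orbifold integrals over its local branches. A form on $Z$ is \textbf{bounded} if its comass is bounded with respect to the maximum of $|\dot t|$, $\|(\mu,\xi)\|$, $|\dot y_i|$ and $\|\dot e\|$. The following is the key result of the article.

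\begin{theorem}\label{key}
\begin{enumerate}[\normalfont(a)]
\item Each branch of $Z$ is cut out transversely and is submersive over $[0,1]$. Bounded top degree forms on $Z$ and on $Z_t$ are integrable.
\item For every universal form $\alpha$ whose degree is the virtual dimension of $\Mbar$,
\begin{align}
\limsup_{M\to\infty}\int_{Z_1}|\alpha\wedge\Theta|\le C^N(2g+n)!\,\|\alpha\|_\wedge.
\end{align}
\end{enumerate}
\end{theorem}

The linearization of \eqref{pde} in $u$ is a compact perturbation of $D_u$, so $Z$ is canonically oriented. Granting part (a), we can identify the integral.

\begin{proposition}[Integral Formula]\label{formula}
Let $\alpha_0$ be a product of closed smooth forms pulled back from $X^n$ and $\Mbar_{g,n}$. Let $\alpha=\alpha_0+d\alpha_1$, where $\alpha$ and $\alpha_1$ are bounded universal forms. For every $M$, the Gromov--Witten invariant of $\alpha_0$ is $\pm\int_{Z_1}\alpha\wedge\Theta$.
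\end{proposition}
\begin{proof}
By \cite[\S1.4]{HWZ17}, the invariant is the integral of $\alpha_0$ over the solution set of any small transverse multisection. By Lemma \ref{aux}(c), it equals $\int_{\Mbar_e\cap\cK^\circ}\alpha_0$ for almost every $e$. At $t=0$ the equation does not involve the $y_i$, and each $\Theta_i$ has fibre integral $1$. So the invariant is $\pm\int_{Z_0}\alpha_0\wedge\Theta$.

It remains to justify Stokes' theorem on $Z_0$ and on $Z$, for bounded forms with bounded differential. The logarithm of the hyperbolic systole is Lipschitz for the Teichm\"uller metric. Let $\vartheta$ be a cutoff which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$, and put $\vartheta_\Lambda=\vartheta(-\log\text{systole}-\Lambda)$. Define
\begin{align}
\chi_\Lambda=\prod_{b,\,\text{anchors}}\big(1-\kappa_b\,\vartheta_\Lambda(\Sigma,p,q)\big)\cdot\prod_i\big(1-\vartheta_\Lambda(\Sigma,p,x_i)\big).
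\end{align}
By Lemma \ref{compact}, $\chi_\Lambda\Theta$ has compact support in $Z$. The functions $\chi_\Lambda$ are Lipschitz uniformly in $\Lambda$, and they equal $1$ on any given compact set for large $\Lambda$. Apply Stokes' theorem with the factor $\chi_\Lambda$ and let $\Lambda\to\infty$. The terms containing $d\chi_\Lambda$ tend to zero by Theorem \ref{key}(a) and dominated convergence.
\end{proof}

\section{Estimates Relative to the Domain}\label{estimates}
Let $Z^V$ be the space of points of $Z$ equipped with a net of $V\le CN$ points. We study it through the map $Z^V\to\cM_{g,n+V}$. Fix a point $\sigma=(\Sigma,p,S)$ of the base.

Tangent vectors at $\sigma$ are harmonic Beltrami differentials $\mu$ for $h_S$, which we norm by $\sup|\mu|$. Near each cusp, solve $\delbar v=\mu$ by the Cauchy transform, with $v=0$ at the puncture, and subtract $\delbar(\chi v)$ for a fixed cutoff $\chi$. This gives a representative of the same tangent vector which vanishes near $p\cup S$ and has $\|\cdot\|_l\le C\sup|\mu|$. We always use this representative.

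\subsection{Boxes}
\begin{lemma}[Finitely Many Evaluations]\label{boxes}
Let $\delta>0$. The maps $u$ such that $(\Sigma,p,u)\in\cK^\circ$ has $S$ as a net are covered by $C_\delta^N$ \textbf{boxes} $\{\exp_{u_0}\xi:\|\xi\|_\cV\le\delta\}$, whose centres $u_0$ are such maps.
\end{lemma}
\begin{proof}
All the adapted metrics involved are equivalent to $\bar h_S$, so all the norms are equivalent. Given $t>0$, choose a $t$-dense set of at most $C_tN$ points in the part of $(\Sigma^\circ,\bar h_S)$ with injectivity radius at least $t$. Cover $X$ by $C_t$ balls of radius $t$. Sort the maps into $C_t^N$ classes according to the balls containing their values at these points. By Lemma \ref{decay}, two maps in one class differ by a section $\xi$ with $\sup|\xi|\le Ct$ and $\|\nabla\xi\|_{l+3,x}\le Cw(x)^2$. Interpolation gives $\|\nabla\xi\|_{l-1,x}\le C\min(t^c,w(x)^2)\le Ct^{c/2}w(x)$. Take $t$ small.
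\end{proof}

Fix a box of small radius $\delta$. As $\Omega$ is closed and fibrewise nondegenerate, the $\Omega$-orthogonal complements of the fibres define an area preserving parallel transport. Transport points along the rays $t\xi$, and carry their labels by the unitary connection. This identifies each $y_i$ with a pair $\hat y_i=(\hat x_i,\hat v_i)$ on the central curve. By Lemma \ref{variation}, the identification has bounded derivatives and moves points by at most $C\delta$. In these coordinates the fibre measure of $\Theta_i$ does not depend on $u$. Let $\bP$ be the probability measure for which the $\hat x_i$ are independent with law $dA_{u_0}/A$.

\subsection{Waiting Times}
Let $\{z_\nu\}$ be a maximal $\rho$-separated subset of $\{w\ge8r\}$ on the central curve. It has at most $CN$ points. A layer \textbf{serves} $z_\nu$ if exactly one of its points $\hat x_i$ lies in $B(z_\nu,10\rho)$, and this point lies in $B(z_\nu,\rho/2)$. Let $s_\nu$ be the first layer which serves $z_\nu$, and let $i_\nu$ be the index of the serving point. Put $s_\nu=\infty$ if there is no such layer.

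\begin{lemma}\label{waiting}
We have $\bP(\text{some }s_\nu=\infty)\le CN(1-c)^M$. For each fixed $a$, the integral of $\prod_\nu s_\nu^a$ over the complementary event is at most $C_a^N$.
\end{lemma}
\begin{proof}
Since $A\asymp N$, a given layer serves a given $z_\nu$ with probability at least $c$. This proves the first claim. Given a set $I$ of indices $\nu$, the number of them served by one layer has mean at least $c|I|$. It changes by at most $C$ when one point moves. By the bounded differences inequality \cite{McD89}, it is zero with probability at most $\exp(-c|I|^2/N)$.

Now prescribe finite values for all the $s_\nu$, and put $n_s=\#\{\nu:s_\nu>s\}$. The layers are independent, so these values occur with probability at most $\exp(-c\sum_sn_s^2/N)$. Moreover,
\begin{align}
\prod_\nu s_\nu^{a+2}\cdot e^{-c\sum n_s^2/N}\le\exp\sum_s\Big(\frac{(a+2)n_s}s-\frac{cn_s^2}N\Big)\le\exp\sum_s\frac{(a+2)^2N}{4cs^2}.
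\end{align}
Finally, the sum of $\prod_\nu s_\nu^{-2}$ over all possible values is at most $C^N$.
\end{proof}

\subsection{Fibrewise Coordinates}
In the box, we divide the variables other than $u$ into an \textbf{active} variable $f\in F$ and the remaining \textbf{passive} ones. We do this in two ways.
\begin{itemize}
\item \emph{Case I} applies when $t=1$ and all $s_\nu$ are finite. We take $f=(\varepsilon s_\nu^{-4}\hat v_{i_\nu})_\nu$, so that $\dim F\le CN$. For small $\delta$ we have $\kappa'_{i_\nu}=\kappa''_{i_\nu}=1$ throughout the box. So $f$ enters \eqref{pde} linearly, through the map $\lambda$ of Lemma \ref{bumps}(b).
\item \emph{Case II} always applies. We take $f=\eta e$, and $\lambda$ is a branch of $\aux$. We cover the box by $C_*$ smaller boxes of radius $\delta_*=1/C_*$, on which the branches are single-valued. We measure $\xi$ from the centre of a smaller box, but keep the coordinates $\hat y_i$.
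\end{itemize}
In both cases $\lambda$ is sufficient at the centre. Put $\cH=\ker D_\lambda$ and $\pi=1-Q_\lambda D_\lambda$, and write $z=(\xi,f)$. From now on, $\dot y_i$ denotes the variation of the passive part of $\hat y_i$.

\begin{lemma}\label{coords}
We can choose $\delta$ and $\varepsilon$ independently of $g,n,\beta,M$, and then $\delta_*$ and $\eta$ independently of $M$, so that the following hold. In Case II, $C$ is to be replaced by $C_*$.
\begin{enumerate}[\normalfont(a)]
\item Fix the passive variables. The solutions with a given value of $\pi z$ have total weight at most $1$, and all solutions have $\|\pi z\|\le C$.
\item Equation \eqref{pde} is transverse in the variable $z$. The quantities $\mu$ and $\pi\dot z$, with the passive variations, are linear coordinates on the tangent space of each branch, and
\begin{align}\label{tangent}
\|\dot z\|\le C\Big(\|\pi\dot z\|+\sup|\mu|+|\dot t|+\|\dot e\|+\sum_ss^{-4}\max_{s(i)=s}|\dot y_i|\Big).
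\end{align}
The term $\|\dot e\|$ is absent in Case II.
\end{enumerate}
\end{lemma}
\begin{proof}
Using parallel transport in $X$, write \eqref{pde} as $\mathsf G(z)=0$, where $\mathsf G$ maps a convex subset of $\cV\oplus F$ to $\cW$. In Case I, omit the auxiliary term for the moment. By Lemma \ref{decay}, the expression for $\delbar_J\exp_{u_0}\xi$ has bounded second derivative. Together with \eqref{rnd-bound} and Lemmas \ref{bumps}(a) and \ref{aux}(b), this shows that $\|d\mathsf G-D_\lambda\|$ is at most $C(\delta+\varepsilon)$ in Case I, and at most $C(\delta+\varepsilon)+C_*(\delta_*+\eta)$ in Case II. Choose the constants to make this at most $1/(4B)$. From $1=\pi+Q_\lambda D_\lambda$ we obtain
\begin{align}\label{inject}
\|z-z'\|\le2\|\pi(z-z')\|+2B\|\mathsf G(z)-\mathsf G(z')\|.
\end{align}
In Case II, it follows that $\pi$ is injective on the solutions of each branch.

In Case I, \eqref{inject} shows that any two solutions with the same $\pi z$, on any branches, are within $C_*\eta$ of each other. For small $\eta$ they all lie in one of the balls of Lemma \ref{aux}(b). There, each branch of the auxiliary term has Lipschitz constant $C_*\eta<1/(4B)$. So \eqref{inject} allows at most one such solution on each branch. Since $\|\pi\|\le C$, this proves (a).

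The infinitesimal version of this argument, with \eqref{rnd-bound} and $\|du\circ\mu\|_\cW\le C\|\mu\|_l$, gives \eqref{tangent}. In particular, the kernel of the linearization in $z$ injects into $\cH$. The dimension of $\cH$ is the index, so the linearization is onto and the injection is an isomorphism.
\end{proof}

The right side of \eqref{pde} depends nonlocally on $u$ only through finitely many numbers: the scales of the coordinates $\zeta$, the cutoffs, and the anchor points. On a Banach space of sufficiently differentiable maps, these are as many times differentiable as we wish. So transversality and elliptic regularity make each branch of $Z$ a smooth manifold carrying a smooth family of curves.

\subsection{The Density}
Let $\fm$ be the measure on $\cM_{g,n+V}$ which gives volume $1$ to the unit ball of each tangent space. Normalize Lebesgue measure $d\mathsf h$ on $\cH$ in the same way. Let $\Omega_S$ be the product of the pullbacks of $\Omega$ by the net points. By Lemma \ref{variation}, $\|\Omega_S\|_\wedge\le C^N$.

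\begin{lemma}\label{density}
Let $\|\alpha\|_\wedge\le1$. In Case I, in the coordinates of Lemma \ref{coords}, we have the following inequality of densities on $Z^V_1$ at points over $\sigma$:
\begin{align}\label{density-bound}
|\alpha\wedge\Omega_S\wedge\Theta|\le C^N\prod_\nu s_\nu^{4\operatorname{rk}\cL}\;d\fm\;d\mathsf h\;d\bP\;d\bP'.
\end{align}
Here $\operatorname{rk}\cL$ is the real rank, and $\bP'$ is a probability measure on the passive labels and $e$. In Case II the same holds, with $\bP'$ a probability measure on the labels, and with the coefficient replaced by a constant $C_{*,\eta}$ independent of $M$.
\end{lemma}
\begin{proof}
Consider Case I. Call a $1$-form or $2$-form \textbf{horizontal} if its comass is at most $1$ for the seminorm $\max(\sup|\mu|,\|\dot z\|)$. Use orthonormal coordinates for each $\dot y_i$. The factor $\varpi$ contributes a probability measure and allows us to set $\dot e=0$.

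Suppose that the label of $y_i$ is passive. By Lemma \ref{variation}, $\Theta_i$ is the sum of its fibre measure and at most $C$ \emph{error terms}. Each error term is a product of three factors: a coefficient bounded by $C/A$ and supported in $\{|\hat v_i|<1\}$, a proper subset of the coordinates of $\dot y_i$, and horizontal forms.

For $i=i_\nu$, the coordinates of the label are horizontal forms multiplied by at most $Cs_\nu^4$. So $\Theta_i$ is a sum of at most $C$ similar terms. Their coefficients are bounded by $Cs_\nu^{4\operatorname{rk}\cL}/A$, and the subset of coordinates need not be proper.

Expand $\alpha\wedge\Omega_S\wedge\bigwedge\Theta_i$ and consider one term. Let $I$ be the set of indices which contribute an error term. After removing the coordinate differentials, we are left with a product of horizontal forms on their common kernel. This kernel is $T_\sigma\cM_{g,n+V}\oplus\cH\oplus W$, where $W$ is spanned by the omitted coordinate directions. Its dimension is at most $C(N+|I|)$, and $W$ contains at least one direction for each $i\in I$. Give this space the norm
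\begin{align}
\max\big(\sup|\mu|,\ \|\pi\dot z\|,\ \max_is(i)^{-2}|\dot y_i|\big).
\end{align}
By \eqref{tangent} and the convergence of $\sum s^{-2}$, horizontal forms have comass at most $C$ for this norm. Its unit ball has volume at least $\prod_{i\in I}s(i)^2$. By Lemma \ref{wedge}, the product of horizontal forms therefore has density at most $C^N\prod_{i\in I}Cs(i)^{-2}$.

Now sum over all terms. Each position $\hat x_i$ carries the measure $dA_{u_0}/A$. Each passive label carries the fibre measure of $\tau$, plus $Cs(i)^{-2}$ times Lebesgue measure on the unit ball. The total mass of the latter measures is at most
\begin{align}
\prod_{s=1}^M(1+Cs^{-2})^N\le C^N.
\end{align}
This proves \eqref{density-bound}. In Case II, $\varpi$ is a bounded multiple of a product of horizontal $1$-forms, and all labels are passive. The same argument applies with $C_*$ in place of $C$, and the last product is still bounded independently of $M$.
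\end{proof}

\subsection{Completing the Proof of Theorem \ref{key}}
By Lemma \ref{nets}(a) and Fubini's theorem, every top degree form $\Psi$ on $Z_t$ satisfies
\begin{align}\label{unfold}
\int_{Z_t}|\Psi|\le\sum_{V\le CN}\frac{C^V}{V!}\int_{Z_t^V}|\Psi\wedge\Omega_S|,
\end{align}
and likewise on $Z$.

For (a), use Case II everywhere. Transversality is Lemma \ref{coords}(b). For fixed $M$, \eqref{tangent} shows that a bounded form has bounded density in the coordinates of that lemma. These coordinates range over sets of bounded measure, with multiplicity at most $1$, in boundedly many boxes. The base has finite volume by Lemma \ref{volume}. So bounded forms are integrable.

For (b), let $\|\alpha\|_\wedge\le1$. In each of the $C^N$ boxes over $\sigma$, use Case I where all $s_\nu$ are finite and Case II elsewhere. By Lemma \ref{coords}(a), integration over $\cH$ costs a factor $C^{\dim\cH}\le C^N$ in Case I, and $C_*$ in Case II. By Lemmas \ref{density} and \ref{waiting}, the integral of $|\alpha\wedge\Omega_S\wedge\Theta|$ along the fibre over $\sigma$ is at most
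\begin{align}
\big(C^N+C_{*,\eta}(1-c)^M\big)\,d\fm.
\end{align}
Integrate over $\sigma$ using Lemma \ref{volume}, insert the result in \eqref{unfold}, and let $M\to\infty$. We obtain the bound
\begin{align}
\sum_{V\le CN}C^N\frac{(2g+n+V)!}{V!}\le C^N(2g+n)!,
\end{align}
since $(2g+n+V)!\le2^{2g+n+V}(2g+n)!\,V!$. This proves Theorem \ref{key}.\qed

\section{Completing the Proof of Theorem \ref{main}}\label{finish}
\subsection{Ancestors}
The ancestor $\langle\bar\tau_{k_1}a_1,\ldots,\bar\tau_{k_n}a_n\rangle_{g,\beta}$ is the invariant of $\prod\ev_i^*a_i\cdot\bar\psi_i^{k_i}$, where $\bar\psi_i$ is the cotangent class on $\Mbar_{g,n}$. It vanishes unless $\sum k_i\le3g-3+n$. Represent the $a_i$ by harmonic forms, and the $\bar\psi_i$ by the forms $\psi_i$ of Lemma \ref{psi}. Evaluation at $p_i$ is bounded on $\cV$, and the harmonic projection of $\mu$ is bounded in the supremum norm. So $\alpha=\bigwedge_i\ev_i^*a_i\wedge\psi_i^{k_i}$ satisfies
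\begin{align}
\|\alpha\|_\wedge\le C^N\prod_i\|a_i\|/k_i!.
\end{align}
By Lemma \ref{psi}(b), Proposition \ref{formula} applies to $\alpha$. Theorem \ref{key}(b) now gives \eqref{main-bound} for ancestors.

\subsection{Descendants}\label{desc}
Call $\beta$ \textbf{effective} if it is a sum of classes of $J$-holomorphic curves. A closed $2$-form $\theta$ satisfies $|\theta(\beta)|\le C\sup|\theta|\,\omega(\beta)$ on such classes. So $|c_1(\beta)|\le C\omega(\beta)$, and the number of effective classes of bounded area grows polynomially. Nonzero effective classes have $\omega(\beta)\ge c$.

We recall the relations of \cite{KM98}. Let $S_0$ be the identity of $H^*(X)$. For $j\ge1$, let $S_j=\sum_{\beta\ne0}S_{j,\beta}q^\beta$, where $(S_{j,\beta}a,a')=\langle\tau_{j-1}a,a'\rangle_{0,\beta}$. These operators are determined by the small quantum product $*$ through
\begin{align}\label{qde}
\omega(\beta)S_{j+1,\beta}\,a=(\omega*S_ja)_\beta-S_{j,\beta}(\omega\cup a),\qquad\beta\ne0.
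\end{align}
For $2g-2+n>0$, the descendants are given by
\begin{align}\label{km}
\sum_\beta q^\beta\Big\langle\prod_i\tau_{k_i}a_i\Big\rangle_{g,\beta}=\sum_\beta q^\beta\sum_{0\le j_i\le k_i}\Big\langle\prod_i\bar\tau_{k_i-j_i}S_{j_i}a_i\Big\rangle_{g,\beta}.
\end{align}

Use the submultiplicative norm $\|S\|=\sum_\beta\|S_\beta\|e^{-\Lambda\omega(\beta)}$. By the ancestor bound, the operator $\omega*$ has finite norm for large $\Lambda$. The operator $S_{j,\beta}$ has degree $2j-2c_1(\beta)$, so it vanishes unless $j\le C\omega(\beta)$. Thus \eqref{qde} gives $\|S_{j+1}\|\le C\|S_j\|/(j+1)$, and hence $\|S_j\|\le C^j/j!$. By \eqref{km}, the descendant is bounded by
\begin{align}
e^{\Lambda\omega(\beta)}C^{g+n}(2g+n)!\prod_i\|a_i\|\sum_{j\le k_i}\frac{C^j}{j!\,(k_i-j)!}.
\end{align}
The inner sum is $(1+C)^{k_i}/k_i!$, and the invariant vanishes for dimension reasons unless $\sum k_i\le CN$. This proves \eqref{main-bound} when $2g-2+n>0$.

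In the remaining cases $n\le2$, and the invariant vanishes unless $\omega(\beta)\ge c$. It is then given by the divisor equation
\begin{align}
\omega(\beta)\Big\langle\prod_i\tau_{k_i}a_i\Big\rangle=\Big\langle\omega,\prod_i\tau_{k_i}a_i\Big\rangle-\sum_j\Big\langle\tau_{k_j-1}(\omega\cup a_j)\prod_{i\ne j}\tau_{k_i}a_i\Big\rangle.
\end{align}
Since $\omega$ is nilpotent, boundedly many applications reduce us to the stable range. Each $k_i$ drops by a bounded amount, which costs a fixed power of $CN$. This completes the proof of Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{conv}]
By \eqref{main-bound}, the terms of $\mathcal F_g$ with given $n,\beta$ have absolute values summing to at most $(4C)^g(2g)!\,(2C\delta)^n(C\delta)^{\omega(\beta)}$. For small $\delta$ this is summable over $n$ and over effective $\beta$.
\end{proof}

\appendix
\section{Estimates in Finite Dimensions}\label{appx}
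\subsection{Wedge Products on a Normed Space}
\begin{lemma}\label{wedge}
Let $U$ be the unit ball of a normed space of dimension $d$. Let $\theta_j$ be forms of degree $1$ or $2$ and comass at most $1$, whose degrees add up to $d$. Then $|\int_U\bigwedge_j\theta_j|\le C^d$, with $C$ universal.
\end{lemma}
\begin{proof}
After adding a line and its coordinate if necessary, we have $d=2k$. Pairing the $1$-forms, we may assume that there are $k$ forms of degree $2$ and comass at most $2$.

A $2$-form $\theta$ of comass $L$ maps $U$ into $L$ times the polar body $U^\circ$. So $|\det\theta|\vol U\le L^d\vol U^\circ$. The Blaschke--Santal\'o inequality \cite{San49} states that $\vol U\cdot\vol U^\circ\le(\pi^k/k!)^2$. Since the determinant is the square of the Pfaffian, we get $|\int_U\theta^k/k!|\le(\pi L)^k/k!$. Finally, $\bigwedge\theta_j$ is the average over all signs $\epsilon_j=\pm1$ of $\epsilon_1\cdots\epsilon_k(\sum\epsilon_j\theta_j)^k/k!$. Taking $L=2k$ gives the bound $(2\pi e)^k$.
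\end{proof}

\subsection{The Volume of the Moduli Space of Curves}\label{teich}
We norm the tangent spaces of $\cM_{g,n}$ by the supremum of the harmonic Beltrami differential. This is within a factor $3$ of the Teichm\"uller norm. It dominates any smooth metric on $\Mbar_{g,n}$, because unit cotangent vectors of the latter are quadratic differentials of bounded $L^1$ norm \cite{Mas76}. Let $\fm$ be the measure which gives each unit ball volume $1$.

\begin{lemma}\label{volume}
We have $\fm(\cM_{g,n})\le C^{g+n}(2g+n)!$, with $C$ universal.
\end{lemma}
\begin{proof}
Fix a small $\ell_0$. We first show that the unit ball has Weil--Petersson volume at least $c^{g+n}\prod\ell$, where the product is over the lengths $\ell<\ell_0$ of simple closed geodesics. Let $\phi$ be a standard Gaussian quadratic differential for the Weil--Petersson norm. Its density is at most $1$, so it suffices to bound the probability that $\sup|\phi|\le C$ from below.

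Cover a neighborhood of the thick part by $C(g+n)$ discs of a fixed radius. By the mean value inequality, $\mathbb E|\phi(x)|^2\le C$ near these discs. So on each disc, $\sup|\phi|\le C$ with probability at least $\frac12$. On a thin cylinder write $\phi=(a+\tilde\phi)\,dz^2$, where $a$ is the constant Fourier coefficient; it vanishes for a cusp. The function $\tilde\phi$ decays exponentially from the ends, while $1/\varrho$ grows at most linearly. So $\tilde\phi\,dz^2$ is bounded by $C$ times the supremum of $|\phi|$ on the discs. On a collar of core length $\ell$, we have $\sup|a\,dz^2|\le C|a|\ell^{-2}$ and $\|\phi\|^2_{L^2}\ge c|a|^2\ell^{-3}$. So $a$ has variance at most $C\ell^3$, and $|a|\le\ell^2$ with probability at least $c\ell$. All these events are symmetric convex sets. By the Gaussian correlation inequality \cite{Roy14}, their intersection has probability at least the product of their probabilities. This proves the claim, and so
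\begin{align}\label{multi}
\fm(\cM_{g,n})\le C^{g+n}\int\sum_\Gamma\prod_{\gamma\in\Gamma}\frac{1_{\ell_\gamma<\ell_0}}{\ell_\gamma}\;d\!\vol_{\rm WP},
\end{align}
where $\Gamma$ runs over all sets of disjoint simple closed geodesics, including the empty set.

By Mirzakhani's integration formula \cite{Mir07}, the integral of $\sum_\Gamma\prod f(\ell_\gamma)$, with $\Gamma$ restricted to one topological type, is $\int P(x)\prod f(x_j)x_j\,dx_j$. Here $P$ is a polynomial with nonnegative coefficients which depends only on the type. As $P$ is increasing in each variable, $\int_0^{\ell_0}P\,dx_j\le\frac2{\ell_0}\int_0^{\ell_0}Px_j\,dx_j$. We may therefore replace each $1/\ell_\gamma$ in \eqref{multi} by $2/\ell_0$. A surface has at most $3g-3+n$ short geodesics, so the integrand is then at most $(1+2/\ell_0)^{3g-3+n}$. Finally, the Weil--Petersson volume of $\cM_{g,n}$ is at most $C^{2g+n}(2g+n)!$; see \cite{Gru01} and \cite[\S2.2]{HMT25}.
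\end{proof}

\subsection{Cotangent Classes}
\begin{lemma}\label{psi}
There is a closed $2$-form $\psi_i$ on $\cM_{g,n}$ with the following properties.
\begin{enumerate}[\normalfont(a)]
\item We have $\|\psi_i^k\|_\wedge\le C^k/k!$ for all $k$, with $C$ universal.
\item It differs from a smooth representative of $\bar\psi_i$ on $\Mbar_{g,n}$ by the differential of a bounded $1$-form.
\end{enumerate}
\end{lemma}
\begin{proof}
Norm the $i$th cotangent line using the canonical coordinate at the cusp, and let $\psi_i$ be the Chern form. By \cite[Corollary 7]{Wol07}, it is $\frac43$ times the Takhtajan--Zograf form of this cusp. Lift a harmonic Beltrami differential to the upper half plane modulo $\bZ$, where $\bar\mu=y^2\sum_{j\ge1}a_je^{2\pi ijz}$. By unfolding, the Takhtajan--Zograf norm squared is $\int|\mu|^2\,dx\,dy$, which is a universal multiple of $\sum|a_j|^2j^{-5}$.

Write $\psi_i=\sum_{s\ge0}\theta_s$, where $\theta_s$ collects the terms with $2^s\le j<2^{s+1}$. Then $\theta_s^{2^s+1}=0$. Parseval's identity at height $y=2^{-s}$ bounds the sum of these $|a_j|^2$ by $C2^{4s}\sup|\mu|^2$. So $\theta_s$ has comass at most $C2^{-s}$. Expanding $\exp(k^2\psi_i)$, we find
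\begin{align}
\frac{k^{2k}}{k!}\|\psi_i^k\|_\wedge\le\prod_{s\ge0}\ \sum_{j\le2^s}\frac{(Ck^22^{-s})^j}{j!}.
\end{align}
A factor with $2^s\ge k$ is at most $\exp(Ck^22^{-s})$. A factor with $2^s<k$ is at most $(k2^{-s})^{2^{s+1}}\exp(C2^s)$. So the product is at most $C^k$, which gives (a).

For (b), let $f$ be the logarithm of the ratio of the canonical norm to a smooth Hermitian norm on $\Mbar_{g,n}$. It is bounded, by Koebe's theorem and the convergence of hyperbolic metrics away from the special points. By (a), $dd^cf$ is bounded too. On each holomorphic disc $t\mapsto t\mu$, with $\sup|\mu|\le1$ and $|t|<\frac12$, the function $f$ is thus bounded and has bounded Laplacian. Its gradient at $0$ is therefore bounded, and so $d^cf$ is a bounded $1$-form.
\end{proof}

\end{document}
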